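# Finite-time blow-up for the forced two-dimensional FENE dumbbell model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove finite-time blow-up for the two-dimensional Navier–Stokes equations coupled to the Fokker–Planck equation of FENE dumbbells, with the full velocity gradient in the drag. The solution starts from equilibrium and is driven by a stress in $L^p_tC^\alpha_x$, $p>1$. The velocity gradient and the polymer stress grow like $(T-t)^{-1}$. The proof rests on an exact, unforced, self-similar singularity of the equations for fully stretched polymers.

**Mathematics Subject Classification:** 35Q30, 35B44, 76A05, 82C31.

## 1 Introduction

The FENE model of a dilute polymer solution is

$$
\begin{cases}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=\operatorname{div}(\sigma+g),\qquad \operatorname{div}u=0,\\
\partial_tf+u\cdot\nabla_xf+\operatorname{div}_R(\nabla u\,Rf)=\operatorname{div}_R(\nabla_Rf+\Gamma Rf).
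\end{cases}\tag{1.1}
$$

Here $x\in\mathbb T^2$ and $(\nabla u)_{ij}=\partial_ju_i$. The elongation $R$ of a polymer lies in the unit disc, and its distribution $f(x,R,t)$ has no flux through the boundary. The spring force $\Gamma R$ and the polymer stress are given by

$$
\Gamma=\frac{2k}{1-|R|^2},\qquad \sigma=\int\Gamma\,R\otimes R\,f\,dR, \tag{1.2}
$$

and $g$ is a prescribed stress. The equilibria are $u=0$, $f=\rho f_\infty$, where $\rho>0$ is the concentration and $f_\infty$ is the probability density proportional to $(1-|R|^2)^k$.

If the disc is replaced by a compact manifold without boundary, as for rod-like particles, the elastic stress is bounded a priori. Global regularity in two dimensions was then proved by Constantin and Masmoudi [2]. Constantin and Seregin [3] gave a quantitative proof, with a double exponential bound on gradients. For FENE dumbbells, two-dimensional regularity holds when $\nabla u$ in the drag is replaced by its antisymmetric part, by Lin, Zhang and Zhang [11] and Masmoudi [12].

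For the actual system (1.1), Masmoudi proved local well-posedness and global existence near equilibrium [12], and global existence of weak solutions [13]. Diffusion in $x$ gives further results [1], as it does for rods with viscous stress [9]. Recent continuation criteria for the closure FENE-P are in [14]. Large-data regularity for (1.1) has remained open, and I know of no blow-up result for it, forced or not.

The obstacle is that $\sigma$ can be as large as $\nabla u$. In a strong extensional flow the polymers are fully stretched along a direction $m=m(\theta)=(\cos\theta,\sin\theta)$, and $\sigma\approx\rho\,(m\cdot\nabla u\,m)\,m\otimes m$ (see [15]). At small scales (1.1) then reduces formally to a transversely isotropic fluid [7]:

$$
\operatorname{div}\Sigma(\nabla u,p,\theta)=0,\qquad \operatorname{div}u=0,\qquad \partial_t\theta+u\cdot\nabla\theta=m^\perp\cdot\nabla u\,m, \tag{1.3}
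$$

where $\eta=\rho/\nu$ and

$$
\Sigma(G,p,\theta)=G+G^T-pI+\eta\,(m\cdot Gm)\,m\otimes m .
$$

This paper shows that the obstacle is real. For large $\eta$, a combination of extension and shear is unstable to waves in $\theta$ of arbitrarily short wavelength. A grown wave can increase the strain felt at smaller scales, where the next wave then grows faster. We turn this feedback into an exact singular solution of (1.3), and show that the kinetic stress follows it up to a subcritical error.

Several ideas come from elsewhere. Waves on affine flows go back to [8, 10]. The reduction to a model in a slow logarithmic scale, with a small Hölder exponent as parameter, follows Elgindi [6]. Blow-up by a cascade, with a force in a subcritical class, follows Córdoba, Martínez-Zoroa and Zheng [4]. Prescribing unstable waves at a final time is common in such constructions; see [5].

**Definition 1.1.** A stress $g$ is *subcritical on $[0,T)$* if it is smooth on $\mathbb T^2\times[0,T)$ and belongs to $L^p(0,T;C^\alpha(\mathbb T^2))$ for some $p>1$ and $\alpha>0$.

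Acting alone in the time-dependent Stokes equations, such a stress produces $\nabla u\in L^p(0,T;L^\infty)$. It cannot by itself create a strain of size $(T-t)^{-1}$.

## 2 Statements of the main result and lemmas

**Theorem 2.1.** *There is an absolute constant $\eta_0$ with the following property. Let $k>1$, $\nu>0$, $\rho\ge\eta_0\nu$ and $q<\infty$. There exist $T>0$ and a subcritical stress $g\in L^\infty(0,T;L^q)$ such that the solution of (1.1) with data $(0,\rho f_\infty)$ is smooth on $[0,T)$, has $u\in L^\infty(0,T;W^{1,q})$, and satisfies, for $t$ near $T$,*

$$
\frac c{T-t}\le|\nabla u(0,t)|\le\|\nabla u(t)\|_{L^\infty}\le\frac C{T-t},\qquad |\sigma(0,t)|\ge\frac c{T-t}.
$$

**Remark.** The force is essential to the proof. It seeds the instability and absorbs inertia and the Brownian corrections to (1.3). The numbers $p-1$ and $\alpha$ obtained are small. The cases $g=0$, $g$ smooth up to time $T$, and $\rho/\nu$ small are not settled here.

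The singularity itself is unforced. Let $J$ be the rotation by $\pi/2$, and let $\tau=T-t$.

**Theorem 2.2.** *Let $\eta\ge\eta_0$. There are $K,\gamma>0$ such that, for every small $\varepsilon>0$, system (1.3) has a solution on $\mathbb R^2\times(-\infty,T)$ of the form*

$$
u=\tau^{1/\varepsilon-1}e^{\vartheta J}U(y),\quad p=\tau^{-1}\Pi(y),\quad \theta=\vartheta+\Theta(y),\quad y=\tau^{-1/\varepsilon}e^{-\vartheta J}x,
$$

*where $\vartheta=\Omega_\infty\log\tau$, $\Omega_\infty\in\mathbb R$, and $U$ is odd. The functions $\nabla U,\Pi,\Theta$ are uniformly Hölder continuous with exponent $\varepsilon/2$. With $m=m(\Theta)$,*

$$
|\nabla U|+|\Pi|\le\frac K{1+|y|^\varepsilon},\qquad m\cdot\nabla U\,m\ge\frac{K^{-1}}{1+|y|^\varepsilon}, \tag{2.1}
$$

$$
|\nabla U(y)-\nabla U(y')|\le\frac K{1+|y|^\varepsilon}\Big(\frac{|y-y'|}{|y|}\Big)^\gamma\quad\text{if }|y-y'|\le |y|/2 . \tag{2.2}
$$

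Along a particle path, with $A(t)=\nabla u$, the function $f/\rho$ is the law of the solution of

$$
dR=(A(t)-\Gamma)R\,dt+\sqrt2\,dW,\qquad R_0\sim f_\infty. \tag{2.3}
$$

For $k>1$ this process stays in the open disc.

**Proposition 2.3.** *Let $A$ be continuous and traceless on $[0,t_*]$.*

*(a) $\mathbb E\,\Gamma(R_t)^{3/2}\le C(1+\sup_{[0,t]}|A|)^{3/2}$.*

*(b) On $[t_0,t_*]$ let $\varsigma>0$ be Lipschitz, with $-\frac32\le\varsigma'\le-\frac12$ and $K^{-1}\le\varsigma(t_0)\le1$. Let $n$ be a unit vector solving $\dot n=An-(n\cdot An)n$. Put $\varsigma_*=\varsigma(t_*)$ and assume*

$$
\sup_{[0,t]}|A|\le\frac K{\varsigma(t)},\qquad n\cdot An\ge\frac1{K\varsigma},\qquad |A(t)-A(t_*)|\le K\varsigma_*^{-1+1/K}\ \text{ if }t_*-t\le\varsigma_*^{3/2}.
$$

*Then, at time $t_*$, with $C,c>0$ depending only on $k$ and $K$,*

$$
\big|\mathbb E[\Gamma R\otimes R]-(n\cdot An)\,n\otimes n\big|\le C\varsigma_*^{-1+c}.
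$$

Theorem 2.2 uses four lemmas, which require some notation.

**Waves.** Let $\mathbf t=(\cos\varphi,\sin\varphi)$, $\mathbf n=J\mathbf t$, $S=\sin\varphi\cos\varphi$ and $E=1+\eta S^2$. For $A=\begin{pmatrix}a&b\\0&-a\end{pmatrix}$, the linearization of $\Sigma$ at $G=A$, $\theta=0$ is $\Sigma_0(G,p)+\theta\Sigma_A$, where

$$
\Sigma_0(G,p)=\Sigma(G,p,0),\qquad \Sigma_A=\eta\begin{pmatrix}b&a\\a&0\end{pmatrix}.
$$

Define

$$
B(\varphi)=-\eta\,\frac{a\cos2\varphi-bS}{E}\ \mathbf t\otimes\mathbf n,\qquad M(\varphi)=-2a+B_{21}.
$$

Then $\mathbf t\cdot(\Sigma_0(B,0)+\Sigma_A)\mathbf n=0$, so there is a scalar $P(\varphi)$ with $(\Sigma_0(B,P)+\Sigma_A)\mathbf n=0$. Consequently, for any profile $F$,

$$
(G,p,\theta)=(B,P,1)\,F(y\cdot\mathbf n)\ \text{ solves }\ \operatorname{curl}G=0,\quad \operatorname{div}(\Sigma_0(G,p)+\theta\Sigma_A)=0. \tag{2.4}
$$

Directions $\varphi\in\mathbb R/\pi\mathbb Z$ are moved by the field $\omega_0=\mathbf n\cdot A\mathbf t$. In the variable $\xi=\cot\varphi$,

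$$
\dot\xi=2a\xi+b,\qquad M=-2a+\eta\,\frac{a(\xi^2-1)-b\xi}{Q},\qquad Q=(1+\xi^2)^2+\eta\xi^2 .
$$

Put

$$
\zeta=\sqrt{4+\eta}\,a+ib,\qquad \Psi=\frac{\eta S\cos2\varphi-i\sqrt{4+\eta}}{E}.
$$

Let $\mu$ be a distribution on the circle of directions, with mass $\Omega=\langle\mu,1\rangle$, and let $\mathsf j$ be a traceless matrix. Comparing entries shows that

$$
A'+\Omega[J,A]+\Omega'J=\langle\mu,B\rangle+\mathsf j
\iff
\begin{cases}\Omega'=\langle\mu,M\rangle+\mathsf j_{21},\\ \zeta'=\langle\mu,\Psi\rangle\,\zeta+\hat{\mathsf j},\end{cases} \tag{2.5}
$$

where $\hat{\mathsf j}=\sqrt{4+\eta}\,\mathsf j_{11}+i(\mathsf j_{12}+\mathsf j_{21})$. Thus waves act on the strain $\zeta$ by complex multiplication.

Our reference flow has $b=-4a$. Then $\dot\xi=2a(\xi-2)$ and $M=aM_*$, with

$$
M_*(\xi)=-2+\eta\,\frac{\xi^2+4\xi-1}{Q},\qquad h:=M_*(2)=-2+\frac{11\eta}{25+4\eta}.
$$

The instability is the fact that $h>0$ for $\eta>50/3$.

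**Lemma 2.4.** *For $\eta\ge\eta_0$ there are $\Lambda\in(0,h)$, $\beta\in(-1,0)$ and a real measure $\mu_*(\xi)\,d\xi$ such that*

$$
\Lambda\mu_*+\partial_\xi\big(2(\xi-2)\mu_*\big)=M_*\mu_*,\qquad \langle\mu_*,\Psi\rangle=-1 .
$$

*The density is smooth for $\xi\ne2$, is $O(|\xi-2|^\beta)$ near $2$, and is $O(|\xi|^{-2-\Lambda/2})$ at infinity.*

**Paths.** For $s\in\mathbb R$ let $w=e^s/(1+e^s)$ and $\bar w=1-w$, so that $w'=w\bar w$. A *path* is a continuous function $z:\mathbb R\to\mathbb C$ with $|z|\le\delta$, where $\delta$ is small. It determines $A(s)$ through

$$
\zeta=\Lambda^{-1}(\sqrt{4+\eta}-4i)\,\bar w\,e^{z}.
$$

Hence $a=\Lambda^{-1}\bar w(1+O(\delta))$ and $b/a=-4+O(\delta)$. For a measure $\mu^\infty$ on $\mathbb R$, set

$$
\mathcal G_z\mu^\infty(s)=\int\Psi(\xi(s))\exp\Big(-\int_s^\infty M\,ds'\Big)\,\mu^\infty(d\xi_\infty),
$$

where $\xi'=2a\xi+b$, $\xi(\infty)=\xi_\infty$, and $M$ is evaluated along this trajectory. Also set $|\mu^\infty|_*=\int(1+|\xi|)^{1+7\Lambda/16}\,d|\mu^\infty|$. Note that $|\mu_*|_*<\infty$.

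**Lemma 2.5.** *If $\delta$ is small, then for every path*

$$
|\mathcal G_z\mu^\infty|+\bar w^{-1}|\partial_s\mathcal G_z\mu^\infty|\le Cw^{3/4}|\mu^\infty|_*,\qquad
|\mathcal G_z\mu_*+w|\le Cw^{3/4}\int_s^\infty\bar w\,|z|\,ds' .
$$

**Spaces.** Fix a small $\gamma\in(0,\beta+1)$. We work on the cylinder with coordinates $(r,\varphi)$, and $s=\varepsilon r$ is the slow variable. Under $\varphi\mapsto\varphi+\pi$, scalars and matrices are even and vectors are odd. Let $|F|_{\gamma,r}$ be the $C^\gamma$ norm on $[r,r+1]\times S^1$. The Banach algebra $\mathcal X_0$ consists of the functions with a limit $F^\infty(\varphi)$ as $r\to\infty$ for which

$$
\|F\|_0=\sup_r|F|_{\gamma,r}+\sup_{r\ge0}e^{\gamma s/4}|F-F^\infty|_{\gamma/2,r}<\infty .
$$

Let $\mathcal X=w^{1/2}\mathcal X_0$, with norm $\|F\|=\|w^{-1/2}F\|_0$. The spaces $\bar w\mathcal X_0$ and $\bar w\mathcal X$ are normed in the same way. For pairs $Z=(G,p)$ with $G$ traceless, put

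$$
\mathcal D^0Z=(G\mathbf n,\ \Sigma_0(Z)\mathbf t),\qquad
\mathcal DZ=\mathcal D^0\partial_rZ+(-\partial_\varphi G\,\mathbf t,\ \partial_\varphi\Sigma_0(Z)\,\mathbf n).
$$

If $y=e^r\mathbf t$, then $\mathcal DZ=|y|(\operatorname{curl}G,\operatorname{div}\Sigma_0(Z))$.

**Lemma 2.6.** *Let $F=F_0+\partial_rF_1+\partial_\varphi F_2$ with $F_i\in\bar w\mathcal X$. There are $Z$ and $\mathsf j=\mathsf j(r)$ in $\bar w\mathcal X$, depending linearly on $F$ and bounded uniformly for small $\varepsilon$, such that $\mathcal DZ+\mathcal D^0\mathsf j=F$.*

Let $\ell(\varphi)=\log|2\sin\varphi|$, and let $*$ denote convolution on $\mathbb R/\pi\mathbb Z$. To a function $\psi(\varphi)$ with mean $\bar\psi$ and a number $\Omega$ we associate the distribution $\mu$ defined by

$$
\ell*\mu=\psi-\bar\psi,\qquad \langle\mu,1\rangle=\Omega. \tag{2.6}
$$

Up to a constant, $\Omega r+\psi$ is then the superposition of the waves $\log|y\cdot\mathbf n|$ with density $\mu$.

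Fix real, smooth, compactly supported densities $\mu_1,\mu_2$ in $\xi$ with $\langle\mu_1,\Psi\rangle=1$ and $\langle\mu_2,\Psi\rangle=i$. For large $X$ and $\varkappa=\varkappa_1+i\varkappa_2$ with $|\varkappa|\le1$, let

$$
\mu^\varkappa=1_{|\xi|\le X}\,\mu_*+\varkappa_1\mu_1+\varkappa_2\mu_2 .
$$

**Lemma 2.7.** *Let $\delta,\gamma$ be small, and let $z$ be a path with $|z|+|z'|\le2\bar w^{\gamma/4}$. Let $\omega_1,\partial_\varphi\omega_1\in\bar w\mathcal X_0$ and $F,\,j(s)\in\bar w\mathcal X$ have norms at most $K$, and put $\omega=\omega_0+\varepsilon\omega_1$. If $\varepsilon\le\varepsilon_0(X,K)$, the system*

$$
\begin{aligned}
\partial_s\psi+\omega\,\partial_\varphi\psi&=-2a\psi+\ell*(B_{21}\mu)-\Omega\,\mathbf t\cdot A\mathbf t+\varepsilon F,\\
\Omega'&=\langle\mu,M\rangle+\varepsilon j
\end{aligned}\tag{2.7}
$$

*has a solution, affine in $\varkappa$, with*

$$
\|\psi\|+\|\Omega\|\le C_X,\qquad \big\|\langle\mu,\Psi\rangle-\mathcal G_z\mu^\varkappa\big\|\le C_{X,K}\,\varepsilon .
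$$

## 3 Proofs of Lemmas 2.4 and 2.5

**Proof of Lemma 2.4.** Let $\Phi'=(M_*-h)/(2(\xi-2))$, with $\Phi(2)=0$. For $\Lambda=h-2(\beta+1)$, the two densities

$$
\mu_\pm=1_{\pm(\xi-2)>0}\,|\xi-2|^\beta e^{\Phi}
$$

solve the equation. They have the stated decay because $M_*=-2+O(\xi^{-2})$ at infinity. It suffices to show that $\langle\mu_+,\Psi\rangle$ and $\langle\mu_-,\Psi\rangle$ are linearly independent over $\mathbb R$. This means $N_+/D_+\ne N_-/D_-$, where

$$
N_\pm=\int\frac{\eta\,\xi(\xi^2-1)}Q\,\mu_\pm\,d\xi,\qquad D_\pm=\int\frac{\eta\,(1+\xi^2)^2}Q\,\mu_\pm\,d\xi .
$$

As $\eta\to\infty$ we have $h\to3/4$ and, locally uniformly in $\xi>0$,

$$
\eta/Q\to\xi^{-2},\qquad e^\Phi\to c\,\xi^{-7/8}e^{-1/(4\xi)} .
$$

On $\xi>2$ the limiting integrand of $D_+$ grows like $\xi^{\beta+9/8}$, so $D_+\to\infty$. The ratio $N_+/D_+$ is therefore an average of $\xi(\xi^2-1)/(1+\xi^2)^2\le1/\xi$ against probability measures that escape to infinity. It tends to $0$.

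Next we bound the part of $D_-$ coming from $\xi<1$, uniformly for large $\eta$ and $\beta\in(-1,-3/4)$. The interval $[1/5,1]$ is harmless.

On $|\xi|\le1/5$ we have $\xi^2+4\xi-1\le-0.16$, so $\Phi'\ge c\eta/Q$. This interval therefore contributes at most $C\int(e^\Phi)'\le C$. Moreover $e^{\Phi(-1/5)}\le Ce^{-c\sqrt\eta}$.

For $\xi\le-1/5$ we have $|\Phi'|\le C/|\xi|$, and $\Phi'\ge1/|\xi|$ once $\xi\le-\eta$. Hence $e^\Phi\le\eta^Ce^{-c\sqrt\eta}/|\xi|$ there, and this half-line contributes $o(1)$.

The same bound holds for the corresponding part of $N_-$. On $[1,2]$ the integrand of $N_-$ is nonnegative, and near $2$ it is at least $c|\xi-2|^\beta$. Thus

$$
N_-\ge\frac c{\beta+1}-C,\qquad D_-\le\frac C{\beta+1}.
$$

Fix $\beta$ close to $-1$. Then $N_-/D_-\ge c>0$ and $0<\Lambda<h$ for all large $\eta$. $\square$

**Proof of Lemma 2.5.** The accumulated strain is $N=\int_s^\infty a=(1+O(\delta))\Lambda^{-1}\log(1/w)$, and

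$$
\xi(s)=2+(\xi_\infty-2)e^{-2N}+O(\delta).
$$

Followed backwards, a trajectory has $M\approx-2a$ during a strain $N_0=\min(N,\frac12\log(1+|\xi_\infty|))$, and $M\approx ha$ afterwards. The deviations from these values integrate to at most $C+C\delta N$. Since $h>\frac78\Lambda$,

$$
-\int_s^\infty M\le\Big(2+\frac78\Lambda\Big)N_0-\frac78\Lambda N+C\delta N+C .
$$

For small $\delta$ this gives

$$
\exp\Big(-\int_s^\infty M\Big)\le C(1+|\xi_\infty|)^{1+7\Lambda/16}\,w^{13/16}. \tag{3.1}
$$

The functions $(1+|\xi|)\partial_\xi\Psi$ and $(1+|\xi|)\partial_\xi M/a$ are bounded, and the first estimate follows.

For $z=0$ we have $w'=\Lambda aw$. By Lemma 2.4, $w\mu_*$ then solves $\partial_s\mu+\partial_\xi((2a\xi+b)\mu)=M\mu$, so $\mathcal G_0\mu_*=-w$.

Now differentiate along the paths $\lambda z$, $0\le\lambda\le1$, and put $I(s)=\int_s^\infty\bar w|z|$. The equation for $\xi$ gives $|\partial_\lambda\xi(s)|\le CI(s)(1+|\xi(s)|)$. Hence

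$$
|\partial_\lambda\Psi(\xi(s))|+\Big|\partial_\lambda\int_s^\infty M\Big|\le C(1+N)\,I(s).
$$

Together with (3.1), this proves the second estimate. $\square$

## 4 Proofs of Lemmas 2.6 and 2.7

**Proof of Lemma 2.6.** The system $(\operatorname{curl}G,\operatorname{div}\Sigma_0)$ has constant coefficients and is elliptic, because $E>0$. Its fundamental solution is homogeneous of degree $-1$ and smooth away from the origin.

Write $F=\int\chi(r-r_0)F\,dr_0$ with a smooth bump $\chi$. Each piece is supported in an annulus; let $Z_{r_0}$ be the corresponding solution given by the fundamental solution. Schauder estimates bound $Z_{r_0}$ near that annulus. Outside it, $Z_{r_0}=O(e^{r_0-r})$. Inside it, $Z_{r_0}-Z_{r_0}(0)=O(e^{r-r_0})$, where $Z_{r_0}(0)$ is the value at $y=0$.

Take a smooth $\chi_1$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. Define

$$
Z=\int\big(Z_{r_0}-Z_{r_0}(0)\chi_1(r-r_0)\big)\,dr_0,\qquad
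\mathsf j=\int Z_{r_0}(0)\,\chi_1'(r-r_0)\,dr_0 .
$$

Then $\mathcal DZ+\mathcal D^0\mathsf j=F$, and

$$
|Z|_{\gamma,r}+|\mathsf j|_{\gamma,r}\le C\int e^{-|r-r_0|}\sum_i|F_i|_{\gamma,r_0}\,dr_0 .
$$

The same holds with $\gamma/2$ in place of $\gamma$. Our weights change by a factor at most $e^{C\varepsilon|r-r_0|}$, so weighted bounds are preserved.

The construction commutes with translations in $r$. It therefore maps $e^{-s}$ times a function of $\varphi$ to a function of the same form. Subtracting this limiting part from each $F_i$ gives the rate of convergence required in $\mathcal X_0$. $\square$

**Proof of Lemma 2.7.** Let $\mathcal Y=C^{\gamma-1}(\mathbb R/\pi\mathbb Z)$, normed by $\sup|\mu(I)|/|I|^\gamma$ over arcs $I$. Multiplication by a $C^1$ function is bounded on $\mathcal Y$. We have $\partial_\varphi\,\ell*=\pi\mathcal H$, where $\mathcal H$ is the Hilbert transform. So (2.6) identifies $\mathcal Y$ with pairs $(\psi-\bar\psi,\Omega)$ with $\psi\in C^\gamma$.

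*The equation for $\mu$.* For a fixed direction $\varphi'$, with normal $\mathbf n'$,

$$
Ay\cdot\nabla\log|y\cdot\mathbf n'|=-\omega_0(\varphi')\,\partial_{\varphi'}\log|y\cdot\mathbf n'|+\text{const}.
$$

Integrating against $\mu$ shows that

$$
\omega_0\partial_\varphi\psi+\Omega\,\mathbf t\cdot A\mathbf t=\ell*\partial_\varphi(\omega_0\mu)
$$

modulo constants. The mean-zero part of the first equation in (2.7), together with the second equation, is thus equivalent to

$$
\partial_s\mu+\partial_\varphi(\omega\mu)=M\mu+\varepsilon(\tilde F+\mathcal C\mu). \tag{4.1}
$$

Here $\tilde F$ corresponds to $(F,j)$ by (2.6). The term $\mathcal C\mu$ has mass zero, and $\ell*\mathcal C\mu=\pi[\mathcal H,\omega_1]\mu$ modulo constants. The classical commutator estimate

$$
\|[\mathcal H,\omega_1]\mu\|_{C^\gamma}\le C\|\omega_1\|_{C^{1,\gamma}}\|\mu\|_{\mathcal Y}
$$

gives $\|\mathcal C\mu\|_{\mathcal Y}\le CK\bar w\|\mu\|_{\mathcal Y}$.

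*The propagator.* Let $\mathcal U(s,s')$ be the propagator of $\partial_s\mu+\partial_\varphi(\omega\mu)=M\mu$. It multiplies by the weight $\exp\int_{s'}^sM$ along trajectories of $\omega$, and then pushes forward. Put $N=|\int_{s'}^sa|$.

Consider trajectories that start in $|\xi|\le X$ and run backwards. After a bounded strain they remain within $O(\delta)$ of $\xi=2$. There they contract exponentially, and $M\ge(h-C\delta)a$. So the weight is at most $C_Xe^{-(h-C\delta)N}$, and its logarithm is uniformly Lipschitz. The inverse flow has Lipschitz constant at most $e^{CN}$, so the push-forward costs a factor $e^{C\gamma N}$ in $\mathcal Y$. Since $h>\Lambda$, for small $\delta$ and $\gamma$ we obtain

$$
\|\mathcal U(s,s')\mu\|_{\mathcal Y}\le C_X\Big(\frac{w(s)}{w(s')}\Big)^{3/4}\|\mu\|_{\mathcal Y}
\quad\text{if }s\le s'\le\infty,\ \operatorname{supp}\mu\subset\{|\xi|\le X\}. \tag{4.2}
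$$

Trajectories that start in $|\xi-2|\ge1$ and run forwards approach $\varphi=0$, where $M\le(-2+C\delta)a$. The same argument gives $\|\mathcal U(s,s')\mu\|_{\mathcal Y}\le C\|\mu\|_{\mathcal Y}$ for $s\ge s'$ and $\mu$ supported in that set.

*Solution.* Let $\chi$ be a cutoff equal to $1$ on $|\xi-2|\le1$ and supported in $|\xi-2|\le2$. Define

$$
\mathcal K\tilde F(s)=-\int_s^\infty\mathcal U(s,s')\chi\tilde F\,ds'+\int_{-\infty}^s\mathcal U(s,s')(1-\chi)\tilde F\,ds' .
$$

If $\|\tilde F\|_{\mathcal Y}\le\bar ww^{1/2}$, the two propagator bounds and $dw=w\bar w\,ds$ give $\|\mathcal K\tilde F\|_{\mathcal Y}\le Cw^{1/2}$.

The measure $\mu^\varkappa$ lies in $\mathcal Y$ because $\gamma<\beta+1$. For small $\varepsilon$, a Neumann series solves

$$
\mu=\mu^h+\varepsilon\mathcal K(\tilde F+\mathcal C\mu),\qquad \mu^h(s)=\mathcal U(s,\infty)\mu^\varkappa .
$$

This solution satisfies (4.1), and

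$$
\|\mu\|_{\mathcal Y}\le C_Xw^{1/2},\qquad \|\mu-\mu^h\|_{\mathcal Y}\le C_{X,K}\,\varepsilon w^{1/2}.
$$

The mean of the first equation in (2.7) reads $\bar\psi'+2a\bar\psi=O(C_X\bar ww^{1/2})$. Solving it from $s=-\infty$ gives $|\bar\psi|\le C_Xw^{1/2}$.

*Estimates.* We now know that $\|\psi(s)\|_{C^\gamma}\le C_Xw^{1/2}$. By (2.7), the derivative of $\psi$ along trajectories, and $\Omega'$, are $O(C_X\bar ww^{1/2})$. Since $|\omega|\le C\bar w$, this gives Hölder continuity in $r$, as well as $|\psi-\psi^\infty|\le C_X\bar w^\gamma$. By interpolation, $\|\psi\|+\|\Omega\|\le C_X$.

Backward trajectories of $\omega$ and $\omega_0$ with the same end point in $|\xi|\le X$ differ by $O(\varepsilon)$. The exponents in their weights differ by $O(\varepsilon\log(1/w))$. Therefore $\langle\mu,\Psi\rangle-\mathcal G_z\mu^\varkappa=O(\varepsilon w^{1/2})$. By (4.1), the $s$-derivative of this difference is $O(\varepsilon\bar ww^{1/2})$. These two bounds give the last assertion. $\square$

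## 5 Proof of Theorem 2.2

### The equations on the cylinder

Put $V=U+\Omega_\infty Jy$. For the ansatz of the theorem, (1.3) becomes

$$
\operatorname{div}\Sigma(\nabla V,\Pi,\Theta)=0,\qquad \operatorname{div}V=0,\qquad (V+y/\varepsilon)\cdot\nabla\Theta=m^\perp\cdot\nabla V\,m . \tag{5.1}
$$

We measure angles from a slowly turning direction $\bar\Theta(s)=\int_{-\infty}^s\Omega$. With $y=e^re^{\bar\Theta J}\mathbf t(\varphi)$ and $H$ traceless, we seek

$$
\Theta=\bar\Theta+\varepsilon\psi,\qquad \nabla V=e^{\bar\Theta J}(\Omega J+H)e^{-\bar\Theta J},\qquad \Pi=p .
$$

Let $\nabla_r=\partial_r+\varepsilon\Omega([J,\cdot]-\partial_\varphi)$ and $\Sigma=\Sigma(H,p,\varepsilon\psi)$. The condition that $\nabla V$ be a gradient and the momentum equation are

$$
\nabla_r(\Omega J+H)\,\mathbf n-\partial_\varphi H\,\mathbf t=0,\qquad \nabla_r\Sigma\,\mathbf t+\partial_\varphi\Sigma\,\mathbf n=0. \tag{5.2}
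$$

Since $V$ is odd, $e^{-\bar\Theta J}V/|y|=\Omega\mathbf n+v_t\mathbf t+v_n\mathbf n$, where

$$
v_t\mathbf t+v_n\mathbf n=\frac12\int_{\varphi-\pi}^\varphi H\mathbf n\,d\varphi' .
$$

With $m=m(\varepsilon\psi)$, the last equation in (5.1) becomes

$$
\partial_s\psi+\omega\,\partial_\varphi\psi=\frac{\varepsilon^{-1}m^\perp\cdot Hm-\Omega v_t}{1+\varepsilon v_t},\qquad
\omega=\frac{v_n-\varepsilon\Omega v_t}{1+\varepsilon v_t}. \tag{5.3}
$$

### Expansion

The unknowns are a path $z$, functions $\psi,\Omega\in\mathcal X$, and pairs $\tilde Z=(\tilde H,\tilde p)$ and $\mathsf j(r)=(\mathsf j_H,\mathsf j_p)$ in $\bar w\mathcal X$. With $\mu$ given by (2.6), set

$$
Z_1=\ell*\big((B,P)\mu\big),\qquad (H,p)=(A,\bar p)+\varepsilon Z_1+\varepsilon^2\tilde Z,
$$

where $\bar p'=\langle\mu,P\rangle+\varepsilon\mathsf j_p$ and $\bar p(\infty)=0$. We impose

$$
\Omega'=\langle\mu,M\rangle+\varepsilon(\mathsf j_H)_{21},\qquad
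z'=w+\langle\mu,\Psi\rangle+\varepsilon\,\hat{\mathsf j}_H/\zeta . \tag{5.4}
$$

Since $\zeta'/\zeta=z'-w$, this is (2.5) with $\varepsilon\mathsf j_H$ in place of $\mathsf j$.

For a smooth function $\mathsf k(\varphi)$, we have

$$
\partial_\varphi\big(\ell*(\mathsf k\mu)-\mathsf k\psi\big)=-\mathsf k'\psi+\pi[\mathcal H,\mathsf k]\mu,
$$

and $[\mathcal H,\mathsf k]$ has a smooth kernel. So $Z_1$ is a smooth multiple of $\psi$ plus integrals of $\psi$ and $\Omega$ against piecewise smooth kernels. It is linear in $A$, and it belongs to $\bar w\mathcal X$.

Taylor's formula shows that (5.3) is the first equation of (2.7), with

$$
\omega_1,\ \partial_\varphi\omega_1\in\bar w\mathcal X_0,\qquad F\in\bar w\mathcal X .
$$

Their norms are bounded in terms of the norms of the unknowns.

In (5.2), the terms of order $\varepsilon$ cancel. To see this, superpose the waves (2.4) with logarithmic profile. The triple

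$$
r\,\langle\mu,(B,P,1)\rangle+\ell*\big((B,P,1)\mu\big)
$$

solves the linearized equations, for each fixed $s$. Its slope in $r$ is the one supplied by the mean terms of (5.2), up to $\varepsilon\mathsf j$. For the first equation this is (2.5). For the second it follows from (2.5), from $\Sigma_0(J,0)=0$, and from the identity

$$
[J,\Sigma_0(A,\bar p)]=\Sigma_0([J,A],0)+\Sigma_A .
$$

After division by $\varepsilon^2$, (5.2) therefore takes the form

$$
\mathcal D\tilde Z+\mathcal D^0\mathsf j=\mathcal F. \tag{5.5}
$$

The right side consists of three kinds of terms:

1. the $s$-derivatives of $Z_1$ and $\psi\Sigma_A$;
2. the operator $\Omega([J,\cdot]-\partial_\varphi)$ applied to the terms of order $\varepsilon$ and higher in $H$ and $\Sigma$;
3. first derivatives of the Taylor remainder of $\Sigma$.

In the first kind we replace $\partial_s\psi$, $\Omega'$ and $z'$ by their values from (2.7) and (5.4), and write $\omega\partial_\varphi\psi=\partial_\varphi(\omega\psi)-\psi\partial_\varphi\omega$. Then $\mathcal F$ is an explicit expression in the unknowns, of the form required by Lemma 2.6. Wherever $\tilde Z$ or $\mathsf j$ occurs in it, it carries a factor $\varepsilon$.

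Consequently, suppose that

$$
\|\psi\|+\|\Omega\|\le K_1,\qquad \|\tilde Z/\bar w\|+\|\mathsf j/\bar w\|\le K_2, \tag{5.6}
$$

and that $|z|+|z'|\le2\bar w^{\gamma/4}$. If $\varepsilon\le\varepsilon_0(K_1,K_2)$, the components of $\mathcal F$ have norm at most $C(K_1)$ in $\bar w\mathcal X$, independently of $K_2$.

### The fixed point

For a large constant $L$, let $\mathsf W=\delta\,\bar w^{\gamma/4}\exp(-Lw^{1/4})$. Let $\mathcal S$ be the set of $(z,\psi,\Omega,\tilde Z,\mathsf j)$ that satisfy (5.6) and

$$
|z|\le\mathsf W,\qquad |z'|\le w^{1/2}\bar w^{\gamma/4}. \tag{5.7}
$$

This set is convex, and it is compact for locally uniform convergence. Given an element of $\mathcal S$, compute $\omega_1$, $F$ and $\mathcal F$ from it, and define a new element, marked by $+$, as follows.

First, $(\tilde Z^+,\mathsf j^+)$ is the solution of (5.5) from Lemma 2.6.

Second, $(\psi^+,\Omega^+)$ is the solution of (2.7) from Lemma 2.7, with $j=(\mathsf j_H)_{21}$. We choose $\varkappa$ so that

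$$
\mathcal R:=w+\langle\mu^+,\Psi\rangle+\varepsilon\,\hat{\mathsf j}_H/\zeta
$$

vanishes at $s=\infty$. Let $o_X=|1_{|\xi|>X}\mu_*|_*$, which tends to $0$ as $X\to\infty$. The limit $\mathcal R(\infty)$ is affine in $\varkappa$, and equals $\varkappa+O(o_X)+O(\varepsilon)$ for $|\varkappa|\le1$. So $\varkappa$ is uniquely determined, and $|\varkappa|\le Co_X+O(\varepsilon)$. Here and below, constants in $O(\varepsilon)$ may depend on $X,K_1,K_2$.

Third, $z^+(s)=-\int_s^\infty\mathcal R$.

To estimate $z^+$, write

$$
\mathcal R=(w+\mathcal G_z\mu_*)+\mathcal R_1,\qquad
\mathcal R_1=\mathcal G_z(\mu^\varkappa-\mu_*)+\big(\langle\mu^+,\Psi\rangle-\mathcal G_z\mu^\varkappa\big)+\varepsilon\,\hat{\mathsf j}_H/\zeta .
$$

By Lemmas 2.5 and 2.7, $\|\mathcal R_1\|\le Co_X+O(\varepsilon)$. Since $\mathcal R_1(\infty)=0$, it follows that

$$
|\mathcal R_1|\le(Co_X+O(\varepsilon))\,w^{1/2}\bar w^{\gamma/4}.
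$$

The function $\mathsf W$ is decreasing, and $\int_s^\infty\bar w=\log(1/w)$. Lemma 2.5 therefore gives

$$
|w+\mathcal G_z\mu_*|\le Cw^{3/4}\log(1/w)\,\mathsf W\le Cw^{1/2}\bar w\,\mathsf W\le-\frac CL\,\mathsf W' .
$$

Integrating,

$$
|z^+|\le\frac CL\,\mathsf W+(Co_X+O(\varepsilon))\,\bar w^{\gamma/4},\qquad
|(z^+)'|\le(C\delta+Co_X+O(\varepsilon))\,w^{1/2}\bar w^{\gamma/4}.
$$

We choose the constants in this order: $\delta$ and $\gamma$ small; $L$ large; $X$ so large that $Co_X\le\delta e^{-L}/4$; $K_1=C_X$; $K_2$ large in terms of $C(K_1)$; and finally $\varepsilon$ small. Then the new element lies in $\mathcal S$.

The map is continuous. Indeed, the convergence at $s=\infty$ is uniform on $\mathcal S$, so the defining integral equations and the equation for $\varkappa$ pass to locally uniform limits, and they determine the image uniquely. The Schauder–Tychonoff theorem gives a fixed point. It solves (5.2)–(5.4).

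### Conclusion

As $r\to-\infty$, the quantities $\psi,\Omega,Z_1,\tilde Z,z',\bar p'$ are $O(w^{1/2})=O(|y|^{\varepsilon/2})$. Hence $\nabla V$, $\Pi$ and $\Theta$ extend to the origin and are Hölder continuous with exponent $\varepsilon/2$. Equations (5.1) hold across the origin, since these fields are bounded there.

Put $\Omega_\infty=\Omega(\infty)$. We have $|\Omega-\Omega_\infty|+|\bar p|\le K\bar w$ and $H=A+O(\varepsilon\bar w)$ in $C^\gamma$, where $\bar w=(1+|y|^\varepsilon)^{-1}$. This gives (2.2) and the upper bound in (2.1). Finally,

$$
m\cdot\nabla U\,m=a\,(1+O(\varepsilon))\ge c\,\bar w . \qquad\square
$$

## 6 Proof of Proposition 2.3

In this section $r_t=|R_t|$. For a one-dimensional Brownian motion $B$,

$$
dr=\Big((a_t-\Gamma)r+\frac1r\Big)dt+\sqrt2\,dB,\qquad a_t=\frac{R\cdot AR}{|R|^2}. \tag{6.1}
$$

For a constant $a$, the stationary law $\pi_a$ of (6.1) has density proportional to $r(1-r^2)^ke^{ar^2/2}$. For $a\ge1$, the variable $a(1-r)$ has a density bounded by $Cx^ke^{-cx}$. Integration by parts then gives

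$$
\mathbb E_{\pi_a}\Gamma^{3/2}\le Ca^{3/2},\qquad \mathbb E_{\pi_a}[\Gamma r^2]=a\,\mathbb E_{\pi_a}r^2+2=a+O(1). \tag{6.2}
$$

The laws $\pi_a$ increase stochastically with $a$, and $r_0\sim\pi_0$. Comparison with the stationary process for $a=1+\sup|A|$ proves (a).

For (b) we may assume that $\varsigma_*$ is small, by (a). Call an event *likely* if its complement has probability at most $C\varsigma_*^c$ for some $c>0$. Define $t_1<t_2<t_*$ by $\varsigma(t_1)=\varsigma_*^{\kappa_1}$ and $\varsigma(t_2)=\varsigma_*^{1/2}$, where $\kappa_1$ is small.

*Alignment.* The component $Y=R\cdot n^\perp$ satisfies

$$
dY=-(n\cdot An+\Gamma)Y\,dt+\sqrt2\,n^\perp\cdot dW .
$$

Since $n\cdot An\ge1/(K\varsigma)$, Gronwall's inequality gives $\mathbb EY(t_1)^2\le C\varsigma(t_1)^c$. Itô's formula and Doob's inequality give the same bound for $\mathbb E\sup_{[t_1,t_*]}Y^2$. So it is likely that $|Y|\le\varsigma_*^c$ on $[t_1,t_*]$.

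*Escape from the centre.* While $r\le1/2$, the spring force is bounded. By Girsanov's theorem, the probability that $r<1/2$ throughout $[t_1,t_2]$ is at most $C\,\mathbb P(|R^0_{t_2}|\le1/2)^{1/2}$. Here $R^0$ solves (2.3) without the spring force, starting from $R_{t_1}$.

Given $R_{t_1}$, the variable $n(t_2)\cdot R^0_{t_2}$ is Gaussian, with variance at least

$$
\int_{t_1}^{t_2}\exp\Big(2\int_t^{t_2}n\cdot An\Big)dt\ \ge\ c\,\varsigma(t_1)\Big(\frac{\varsigma(t_1)}{\varsigma(t_2)}\Big)^{c}.
$$

For small $\kappa_1$ this is a negative power of $\varsigma_*$. So it is likely that $r$ reaches $1/2$ before time $t_2$.

*Stretching.* Let $\kappa$ be much smaller than all the exponents above. It is likely that

$$
|B_t-B_{t'}|\le\varsigma_*^{-\kappa}|t-t'|^{1/2-\kappa}\quad\text{on }[t_1,t_*].
$$

Work on the intersection of these three events. The drift in (6.1) is at least $c/\varsigma$ whenever $1/4\le r\le1-C\varsigma$, and the oscillation of $B$ on $[t_1,t_*]$ is $o(1)$. Hence $r$ stays above $1/4$ after reaching $1/2$.

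Let $t$ lie in the window $\mathcal I=[t_*-\varsigma_*^{3/2},t_*]$. Since $\int_{t_2}^t\varsigma^{-1}$ is large, there is a last time $t-d\le t$ at which $1-r\le C\varsigma$. Then

$$
1-r_t\le C(\varsigma_*+d)-c\log(1+d/\varsigma_*)+\sqrt2\,\varsigma_*^{-\kappa}d^{1/2-\kappa}.
$$

The right side is negative if $d\ge\varsigma_*$. Maximizing over $d\le\varsigma_*$ gives

$$
1-r\le\varsigma_*^{1-7\kappa}\quad\text{on }\mathcal I .
$$

*Local equilibrium.* Let $a_*=n\cdot An$ at time $t_*$. On $\mathcal I$, let $\bar r$ be the stationary solution of (6.1) for the constant $a_*$, driven by the same $B$. As above, it is likely that $1-\bar r\le\varsigma_*^{1-7\kappa}$ on $\mathcal I$. It is also likely that $1-\bar r(t_*)\ge\varsigma_*^{1+\kappa}$.

By alignment and the hypothesis on $A$, we have $|a_t-a_*|\le\varsigma_*^{-1+c}$ on $\mathcal I$, with $c$ independent of $\kappa$. Subtracting the equations,

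$$
\frac d{dt}|r-\bar r|\le-\varsigma_*^{-2+15\kappa}|r-\bar r|+\varsigma_*^{-1+c}.
$$

At time $t_*$ this gives $|r-\bar r|\le2\varsigma_*^{1+c-15\kappa}$, and hence $|\Gamma(r)-\Gamma(\bar r)|\le C\varsigma_*^{-1+c-17\kappa}$.

On the likely event we also have $R\otimes R=n\otimes n+O(\varsigma_*^c)$. On its complement we use (a), (6.2) and Hölder's inequality. Thus

$$
\mathbb E[\Gamma R\otimes R]=\mathbb E[\Gamma(\bar r)\bar r^2]\,n\otimes n+O(\varsigma_*^{-1+c'})
$$

for some $c'>0$, and (6.2) completes the proof. $\square$

## 7 Proof of Theorem 2.1

Take the solution of Theorem 2.2 with $\eta=\rho/\nu$, where $\varepsilon<1/q$ and $\varepsilon K$ is small. Let $T$ be small. Constants may now depend on $\varepsilon$ and $T$, except for multiples of $K$.

**The velocity.** Mollify $U$, $\Pi$, $\Theta$ and $\Sigma(\nabla U,\Pi,\Theta)$ in $y$, with an even kernel, at scale $\tau^{4/\varepsilon}$. Denote the resulting fields, in physical variables, by $u^\flat,p^\flat,\theta^\flat,\Sigma^\flat$. They are smooth for $t<T$, and $\operatorname{div}\Sigma^\flat=0$.

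By Hölder continuity, mollification changes $\nabla U$, $\Pi$, $\Theta$ and $\Sigma$ by $O(\tau^2)$. The commutator of mollification with transport by the Lipschitz field $V+y/\varepsilon$ is also $O(\tau^2)$. So is the term produced by the changing mollification scale. With $m^\flat=m(\theta^\flat)$, we get

$$
\Sigma^\flat=\Sigma(\nabla u^\flat,p^\flat,\theta^\flat)+O(\tau),\qquad
(\partial_t+u^\flat\cdot\nabla)\theta^\flat=m^{\flat\perp}\cdot\nabla u^\flat\,m^\flat+O(\tau). \tag{7.1}
$$

Let $\chi(x,t)=\chi_0(t)\chi_1(x/\tau)$. Here $\chi_0=0$ near $t=0$ and $\chi_0=1$ for $t\ge T/2$, while $\chi_1$ is radial, equals $1$ on $B_{1/2}$, and is supported in $B_1$. Write $u^\flat=\nabla^\perp\phi$ with $\phi(0,t)=0$. Define, on $\mathbb T^2$,

$$
u=\nabla^\perp(\chi\phi),\qquad p=\nu\chi p^\flat .
$$

By (2.1),

$$
|\nabla u|\le\frac{CK}\varsigma,\qquad |u|\le\frac{CK|x|}\varsigma,\qquad\text{where }\varsigma=\tau+|x|^\varepsilon. \tag{7.2}
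$$

In particular $u\in L^\infty(0,T;W^{1,q})$. Along particle paths, $|\frac d{dt}|x|^\varepsilon|\le C\varepsilon K\le\frac12$, so $-\frac32\le\varsigma'\le-\frac12$.

Let $f$ solve the Fokker–Planck equation with this velocity and with data $\rho f_\infty$. Energy estimates in $L^2(dR/f_\infty)$ show that $f$ is smooth in $(x,t)$ for $t<T$. So is $\sigma$, which is a bounded linear functional on that space because $k>1$. Proposition 2.3(a) gives

$$
|\sigma|\le C/\varsigma. \tag{7.3}
$$

**The force.** Set $g=g_1+g_2$, where

$$
g_1=\nu\chi\Sigma^\flat-\big(\nu(\nabla u+\nabla u^T)+\sigma-pI\big),
$$

$$
g_2=\nabla\Delta^{-1}F,\qquad F=\partial_tu+u\cdot\nabla u-\nu\Sigma^\flat\nabla\chi .
$$

The field $F$ has mean zero, and $(u,p,f)$ solves (1.1) with this $g$. Smooth solutions are unique, by the usual energy estimate for differences (see [12]).

The field $F$ is supported in $|x|\le\tau$, and $|F|\le C/(\tau\varsigma)$. Hence

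$$
|g_2|\le C\tau^{-\varepsilon}\min(1,\tau/|x|).
$$

Together with (7.2) and (7.3), this gives $|g|\le C/\varsigma$. Thus $g\in L^\infty(0,T;L^q)$.

We claim that, for some $c>0$,

$$
\|g(t)\|_{L^\infty}\le C\tau^{-1+c}. \tag{7.4}
$$

This is clear for $t\le T/2$, and at points where $|x|^\varepsilon\ge\tau^{3/4}$. So consider a particle with $|x|^\varepsilon\le\tau^{3/4}$ at a time $t_*>T/2$.

At all earlier times this particle has $|x|^\varepsilon\le2\tau^{3/4}$. It therefore lies in the region $\chi=1$ throughout $[T/2,t_*]$. Let $A=\nabla u$ along its path, and let $n$ solve $\dot n=An-(n\cdot An)n$ with $n(T/2)=m^\flat$. By (7.1), the angle $\phi_0$ between $n$ and $m^\flat$ satisfies

$$
\dot\phi_0=-2(m^\flat\cdot Am^\flat)\,\phi_0+O(\phi_0^2/\varsigma)+O(\tau).
$$

By (2.1), $m^\flat\cdot Am^\flat\ge c/\varsigma$. For small $T$, the angle $\phi_0$ therefore stays small and is $O(\varsigma^c)$. In particular $n\cdot An\ge c/\varsigma$.

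The final window of Proposition 2.3(b) has length $\varsigma_*^{3/2}\le C\tau^{9/8}$. Over this window, the relative changes in $y$ and $\tau$, and the change in $\vartheta$, are $O(\tau^{1/8})$. By (2.2), $A$ varies there by $O(\varsigma_*^{-1+\gamma/8})$. Proposition 2.3(b) now applies and yields

$$
\sigma=\rho\,(m^\flat\cdot\nabla u\,m^\flat)\,m^\flat\otimes m^\flat+O(\varsigma^{-1+c}). \tag{7.5}
$$

Since $\rho=\nu\eta$, (7.1) and (7.5) give $|g_1|\le C\varsigma^{-1+c}\le C\tau^{-1+c}$. This proves (7.4).

**Hölder continuity of the force.** The derivatives of $u$, $p$ and $\Sigma^\flat$ are bounded by powers of $1/\tau$. So is $\exp\int_0^t\|\nabla u\|_{L^\infty}$.

Solve (2.3) with the same noise and the same initial value along the paths that end at $x$ and $x'$. The spring force is monotone, so $|R-R'|\le C\tau^{-C}|x-x'|$. Also

$$
|\Gamma R\otimes R-\Gamma'R'\otimes R'|\le C|R-R'|^{1/2}\big(\Gamma^{3/2}+\Gamma'^{3/2}\big).
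$$

By Proposition 2.3(a), $\|\sigma(t)\|_{C^{1/2}}\le C\tau^{-C}$, and the same bound follows for $g$. Interpolating with (7.4), we find for small $\alpha>0$ that

$$
\|g(t)\|_{C^\alpha}\le C\tau^{-1+c/2}.
$$

Hence $g\in L^p(0,T;C^\alpha)$ for some $p>1$, and $g$ is subcritical.

Finally, $\varsigma=\tau$ at $x=0$. The upper bound on $\nabla u$ is (7.2). The lower bounds on $\nabla u(0,t)$ and $\sigma(0,t)$ follow from (2.1) and (7.5). $\square$
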